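\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defi}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\dv}{div}

\title{The rank of a hyperbolic $3$-manifold as an isoperimetric bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Heegaard genus of a closed hyperbolic $3$-manifold is known to bound the product of its Cheeger constant and its volume. We prove the same bound with the rank of the fundamental group in place of the genus: $h(M)\vol(M)\le 8\pi(\rk\pi_1M-1)$. The result holds for all lattices in $\Isom(\HH^3)$. It follows that every expanding tower of covers has positive rank gradient, that the rank of a congruence arithmetic Kleinian group is comparable to its covolume, and that arithmetic Kleinian groups of bounded rank fall into finitely many commensurability classes.
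\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

\paragraph{Contents and applications.}
The {\em rank} $\rk\Gamma$ of a group is its least number of generators. For a lattice in $\Isom(\HH^3)$ it is at most a constant times the covolume \cite{gelander}. There is no opposite inequality in general, since the cyclic covers of a fibered manifold have bounded rank. These covers are long and thin, and their Cheeger constants tend to $0$. This leaves the following problem:
\begin{quote}
{\em Does the rank grow linearly with the volume in a family of hyperbolic $3$-manifolds whose Cheeger constants are bounded away from $0$?}
\end{quote}
The basic example is the family of congruence covers of an arithmetic manifold. The problem arises from the work of Lackenby \cite{lackenby:heegaard, lackenby:rank}, who proved linear growth for the Heegaard genus, and from that of Ab\'ert and Nikolov \cite{AN}, who related it to the cost of group actions. Rational homology gives no information here: along a normal tower with trivial intersection, the first Betti number is sublinear.

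In this paper we answer the question affirmatively, with an explicit constant and with no hypothesis on the injectivity radius. Among the consequences are the following.
\begin{enumerate}
\item[(1)] A congruence arithmetic lattice in $\mathrm{PSL}_2(\mathbb C)$ of covolume $V$ needs at least $1+V/100$ generators (Corollary \ref{cor:arith}(a)).
\item[(2)] For each $r$, the arithmetic lattices in $\mathrm{PSL}_2(\mathbb C)$ with $r$ generators lie in finitely many commensurability classes (Corollary \ref{cor:arith}(b)).
\item[(3)] Every closed orientable hyperbolic $3$-manifold has a tower of normal covers in which the injectivity radius tends to infinity and the rank grows linearly. Its rank gradient depends on the choice of the tower (Corollary \ref{cor:gradient}).
\end{enumerate}

\paragraph{Form of the main result.}
Let $\Lambda\subset\Isom(\HH^3)$ be a lattice, possibly non-uniform and with torsion, and let $V(\Lambda)$ be its covolume. The {\em isoperimetric profile} $I_\Lambda(v)$ is the least boundary area of a subset of volume $v$ in $\HH^3/\Lambda$. Theorem \ref{thm:main} states that
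\[
I_\Lambda(v)\le 4\pi(r-1)\qquad\text{for all } 0<v<V(\Lambda),
\]
whenever $\Lambda$ contains a subgroup with $r$ generators whose limit set is the whole sphere. Taking the subgroup to be $\Lambda$ and $v=V(\Lambda)/2$ gives the inequality of the abstract. The freedom to take a proper subgroup is what leads to (2).

\paragraph{Method of proof: wrapping in a cover of a subdomain.}
For simplicity, let $M$ be a closed manifold with $\rk\pi_1M=r$, and suppose that bisecting $M$ requires area much larger than $r$. Start with a bouquet of $r$ geodesic loops generating $\pi_1M$. Enlarge it by geodesic triangles, each having two sides already present. We show inductively that the resulting complex $K$ lies in a region with less than half of the volume and with boundary area about $4\pi r$. Adding a triangle raises the area by a bounded amount, and two operations bring it back down.
\begin{enumerate}
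\item[1.] A variational argument replaces the region by a {\em mean convex} domain $W\supset K$, still with less than half of the volume. In its own path metric, $W$ has curvature $\le-1$.
\item[2.] The complex lifts to the cover of $W$ determined by the $r$ loops. There it is enclosed by a surface of total genus $\le r$. Since $K$ has no convex corners, the complement of its lift also has curvature $\le -1$. We straighten the surface in this complement and project the enclosed region to $W$.
\end{enumerate}
Eventually $K$ contains the faces of tetrahedra filling more than half of $M$. The domain $W$ must then contain these tetrahedra, which is impossible.

\paragraph{The role of dimension three.}
The rank enters through one topological fact: the total genus of the boundary of a compact orientable $3$-manifold is at most its first Betti number. We have no control over the topology of $W$ itself, which is why we pass to a cover. For torsion-free lattices in simple Lie groups of higher rank the behavior is the opposite one: the rank is sublinear in the covolume \cite{FMW}.

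\paragraph{Relation to previous work.}
For a closed orientable $M$ of Heegaard genus $g$, the inequality $h(M)\vol(M)\le8\pi(g-1)$ is due to Lackenby \cite{lackenby:heegaard}. One has $\rk\pi_1M\le g$, and the difference can be arbitrarily large \cite{li}, so our inequality is stronger. The closest result on the rank known to us is that of Biringer and Souto \cite{BS}, see also \cite{BS:thick}. They prove that there are only finitely many closed hyperbolic $3$-manifolds with rank bounded above and with spectral gap and injectivity radius bounded below. They also obtain (2) for closed manifolds with a lower bound on the injectivity radius. Their method uses geometric limits at a fixed rank and does not give a linear estimate.

The idea of enclosing geodesics by a surface of bounded genus in a cover of a subdomain, and then tightening the surface in the complement of the geodesics, comes from the proof of tameness by Calegari and Gabai \cite{CG}. The use of singular $\CAT(-1)$ metrics for the tightening is due to Soma \cite{soma}. Proposition \ref{prop:cat} is a hyperbolic form of the curvature bound for two-convex sets, see \cite{AKP}, which goes back to Shefel. The variational problem of \S\ref{subsec:hull} is the standard one for prescribed mean curvature. Our contribution is to alternate wrapping with the passage to a mean convex domain, so that the volume stays under control throughout the induction.

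The standard results that we use are stated in Appendix \ref{app}, with labels (P1)--(P5), (C1)--(C4) and (T).

\section{Mean convex neighborhoods}

\subsection{The isoperimetric profile of a lattice}\label{subsec:profile}

Let $\Lambda\subset\Isom(\HH^3)$ be a lattice. By Selberg's lemma, it has a normal subgroup $\Lambda'$ of finite index which is torsion-free and preserves orientation. We fix one and put
\[
M=\HH^3/\Lambda',\qquad G=\Lambda/\Lambda',\qquad n=|G|.
\]
Thus $M$ is an oriented manifold of volume $nV(\Lambda)$. The word {\em invariant} will refer to the action of $G$. We write $P(E)$ for the perimeter of a measurable set $E$.

\begin{defi}
For $0<v<V(\Lambda)$ we put
\[
I_\Lambda(v)=\inf\bigl\{P(E)/n \ \big|\ E\subset M \text{ invariant},\ \vol(E)=nv\bigr\}.
\]
The {\em Cheeger constant} $h(\Lambda)$ is the infimum of $I_\Lambda(v)/v$ over $0<v\le V(\Lambda)/2$.
\end{defi}

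These numbers do not depend on $\Lambda'$. The following construction produces invariant sets.

\begin{lem}[Averaging]\label{lem:average}
Let $E\subset M$ have finite perimeter. For $1\le k\le n$, let $E_k$ be the set of points lying in $gE$ for at least $k$ elements $g\in G$. Then $E_k$ is invariant, lies between $\bigcap_g gE$ and $\bigcup_g gE$, and
\[
\sum_kP(E_k)\le nP(E),\qquad \sum_k\int_{E_k}f=n\int_Ef
\]
for every invariant integrable function $f$.
\end{lem}

\begin{proof}
We have $\sum_k1_{E_k}=\sum_g1_{gE}$. Integrate this against $f$, and apply the coarea formula (P2).
\end{proof}

\subsection{Small sets and their neighborhoods}\label{subsec:hull}

We say that $E$ {\em surrounds} a compact set $K$ if, up to a null set, $E$ contains an open neighborhood of $K$. Fix numbers $0<v<V(\Lambda)$ and $0<c<I_\Lambda(v)$.

\begin{defi}\label{def:small}
(a) An invariant compact set $K\subset M$ is {\em small} if it is surrounded by an invariant set $A$ with $\vol(A)<nv$ and $P(A)<nc$.

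(b) A {\em mean convex domain} is a closed subset $W\subset M$ which is a smooth $3$-dimensional submanifold with compact boundary of mean curvature $\ge0$. The sign is chosen so that a round ball is mean convex. We allow $W$ to be disconnected and to contain cusps.
\end{defi}

\begin{prop}\label{prop:hull}
Every small set $K$ lies in the interior of an invariant mean convex domain $W$ with $\vol(W)<nv$.
\end{prop}

\begin{proof}
{\bf Step 1. The variational problem.}
There is $\eta>0$ such that every invariant $E$ with $P(E)\le nc$ satisfies $|\vol(E)-nv|>\eta$. Otherwise (P1) would give an invariant set of volume $nv$ and perimeter $\le nc$, contrary to $c<I_\Lambda(v)$.

Let $A$ be as in Definition \ref{def:small}(a). Choose $\rho>0$ so that $A$ contains almost all of the $2\rho$-neighborhood of $K$, and so that the closed $\rho$-balls centered on $K$ are embedded and have volume $<\eta/n$. Choose a smooth invariant function $f\ge0$, supported in the $2\rho$-neighborhood of $K$, with $f>3\coth\rho$ on the $\rho$-neighborhood. Put
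\[
J(E)=P(E)-\int_Ef.
\]
By (P1), $J$ has a minimizer $W$ among invariant sets of volume $\le nv$. Since $\int_Wf\le\int_Af$, we have $P(W)\le P(A)<nc$. Therefore $\vol(W)<nv-\eta$.

{\bf Step 2. Removing the constraints.}
We claim that
\begin{equation}\label{eq:locmin}
J(W)\le J(E)\quad\text{for every $E$, invariant or not, with }\vol(E\,\triangle\,W)\le\eta/n.
\end{equation}
Indeed, each set $E_k$ of Lemma \ref{lem:average} differs from $W$ only inside $\bigcup_g g(E\,\triangle\,W)$. So it has volume $\le nv$, and $nJ(W)\le\sum_kJ(E_k)\le nJ(E)$.

By (P5), after a change on a null set, $W$ is closed and has smooth boundary of mean curvature $f\ge0$.

{\bf Step 3. $W$ contains $K$.}
Let $B$ be a $\rho$-ball centered on $K$, with radial coordinate $s$. The vector field $X=(\sinh s/\sinh\rho)\,\partial_s$ has norm $\le1$ on $B$, is the unit normal on $\partial B$, and has divergence $3\cosh s/\sinh\rho\le3\coth\rho$. By (P2) and the divergence theorem,
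\[
P(W\cup B)-P(W)\le P(B)-P(W\cap B)\le\int_{B\setminus W}\dv X .
\]
If $B\setminus W$ had positive volume, we would get $J(W\cup B)<J(W)$, contradicting \eqref{eq:locmin}. Hence $B\subset W$.

{\bf Step 4. $\partial W$ is compact.}
Write a cusp of $M$ as $T\times[0,\infty)$ with metric $e^{-2s}g_T+ds^2$, where $g_T$ is flat. Put $T_s=T\times\{s\}$ and $C_s=T\times(s,\infty)$. Let $a(s)$ be the area of $\partial W\cap C_s$, and let $l(s)$ be the length of $\partial W\cap T_s$. For large $s$ the function $f$ vanishes on $C_s$, and \eqref{eq:locmin} applies to $W\cup C_s$ and to $W\setminus C_s$. So, for almost all large $s$,
\[
a(s)\le\min\bigl\{\operatorname{area}(T_s\cap W),\ \operatorname{area}(T_s\setminus W)\bigr\}\le C\,l(s)^2 .
\]
The second inequality is the isoperimetric inequality on a flat torus; its constant $C$ is unchanged by scaling. The coarea formula gives $-a'\ge l$ almost everywhere. Thus the decreasing function $\sqrt a$ has derivative $\le-1/(2\sqrt C)$ at almost all large $s$ where it is positive. It must vanish for large $s$.
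\end{proof}

\begin{rem}\label{rem:aspherical}
By (C1), a component of a mean convex domain is a complete, locally $\CAT(-1)$ space in its path metric. By (C3) it is aspherical. Its interior is therefore the interior of a compact orientable aspherical $3$-manifold, obtained by truncating the cusps.
\end{rem}

\section{Wrapping of balanced complexes}

In this section we enclose a complex in a region whose perimeter is bounded by the rank of the complex, regardless of its size. The group $G$ plays no role here.

\subsection{Balanced polyhedra and their complements}

\paragraph{Links.}
Let $N$ be a hyperbolic $3$-manifold, possibly with boundary. A {\em polyhedron} in $N$ is a finite union $K$ of immersed compact geodesic simplices of dimension $\le2$, lying in the interior of $N$. The simplices may intersect in any way. Near a point $y\in K$, the set $K$ is the geodesic cone over its {\em link} $\Lk_yK$, a finite union of points and great circle arcs in the unit sphere $S^2\subset T_yN$. The points whose link is not a great circle lie in a finite union of geodesic segments and points.

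\begin{defi}
A polyhedron is {\em balanced} if none of its links is contained in an open hemisphere.
\end{defi}

A point of a simplex which is not a vertex lies inside a segment of that simplex. So the condition needs to be checked only at vertices. In particular, a balanced polyhedron $K$ stays balanced if we add a triangle with vertices in $K$.

\begin{lem}\label{lem:links}
Let $K$ be a connected balanced polyhedron containing a nondegenerate triangle. Then every neighborhood of $K$ contains a balanced polyhedron $K'\supset K$ all of whose links are connected.
\end{lem}

\begin{proof}
We add finitely many thin triangles with vertices in the polyhedron.

The points whose link consists of exactly two antipodal points form finitely many open geodesic arcs. No closed geodesic occurs among these, as it would be all of $K$. Let $\sigma$ be such an arc, leaving an endpoint $y$ in the direction $u$. The link at $y$ is neither $\{u\}$ nor $\{u,-u\}$, so it contains some $u'\ne\pm u$. Add the triangle spanned by $\sigma$ and a very short segment in the direction $u'$. After doing this for all the arcs, we may assume that $K$ is a union of nondegenerate triangles. Then no link has an isolated point.

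Away from a finite set, $K$ is now locally a union of half-planes with a common edge, and its link is connected. Let $y$ be a point with disconnected link. Choose $u,u'$ in different components of $\Lk_yK$ at the least possible distance. This distance is less than $\pi$, since the components are not points. By minimality, the open arc from $u$ to $u'$ misses the link. Add the triangle with vertices $y$, $\exp_y(tu)$, $\exp_y(tu')$, where $t$ is so small that $K$ is a cone in the ball of radius $2t$ about $y$.

This lowers the number of components of $\Lk_yK$. The new triangle meets $K$ only in its two radial sides. At a point $y'\ne y$ of these sides, the old link and the link of the triangle are both connected and share the direction towards $y$. At the remaining points of the triangle, the link is that of the triangle alone. So no new disconnected link appears, and we conclude by induction.
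\end{proof}

\paragraph{The curvature of the complement.}

\begin{prop}\label{prop:cat}
Let $N$ be a metrically complete hyperbolic $3$-manifold with smooth mean convex boundary. Let $K\subset N$ be a balanced polyhedron with connected links. Then the completion of each component of $N\setminus K$ in its path metric is locally $\CAT(-1)$.
\end{prop}

\begin{proof}
Away from $K$ this is (C1). A point of the completion lying over $y\in K$ corresponds to a component $R$ of $S^2\setminus\Lk_yK$. It has a neighborhood isometric to a neighborhood of the apex in the hyperbolic cone over $\ol R$, the completion of $R$ in its path metric. By (C2), we need to show that $\ol R$ is $\CAT(1)$.

The link is a connected graph with at least one edge. So $\ol R$ is a piecewise spherical closed disk with interior $R$. Its own links are intervals and circles of length $2\pi$, so it is locally $\CAT(1)$. By (C2), it remains to exclude an embedded closed geodesic $\gamma\subset\ol R$ of length $<2\pi$.

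Such a $\gamma$ is a polygon bounding a disk $D\subset\ol R$. All angles of $D$ are $\ge\pi$, since otherwise $\gamma$ could be shortened inside $D$. By the Gauss--Bonnet formula, $D$ has area $\ge2\pi$.

On the other hand, the image of $\gamma$ in $S^2$ has length $<2\pi$, so it lies in a closed round cap $C$ of radius $<\pi/2$. The interior $D^\circ\subset R$ is an open subset of $S^2$ whose frontier lies in $C$. Hence the connected set $S^2\setminus C$ is either contained in $D^\circ$ or disjoint from it. Since $K$ is balanced, $S^2\setminus C$ contains a point of $\Lk_yK$, and this point is not in $D^\circ$. Therefore $D^\circ\subset C$, and $D$ has area $<2\pi$, a contradiction.
\end{proof}

\subsection{The wrapping theorem}

We call a map from a simplex to $\HH^3$ {\em straight} if, in the hyperboloid model, it is the radial projection of an affine map into the open future cone. Its image is the convex hull of the images of the vertices. Its restriction to any smaller affine simplex is again straight.

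\begin{defi}\label{def:complex}
A {\em balanced complex} in $M$ consists of a compact connected piecewise linear space $L$, written as a finite union of simplices of dimension $\le 2$, and a continuous map $\varphi:L\to M$ such that:
\begin{enumerate}
\item[(1)] On each of the simplices, $\varphi$ lifts to a straight map.
\item[(2)] For each vertex $x$ of one of the simplices, consider the segments which start at $x$, lie in one of the simplices, and have nonconstant image. The initial directions of these images are not contained in an open hemisphere.
\end{enumerate}
The simplices are not required to meet face to face.
\end{defi}

\begin{thm}[Wrapping]\label{thm:wrap}
Let $W\subset M$ be a mean convex domain, and let $(L,\varphi)$ be a balanced complex with image in the interior of $W$. Suppose that $\pi_1L$ is generated by $k\ge1$ elements. Then, for every $\eps>0$, the set $\varphi(L)$ is surrounded by a set $A\subset W$ with
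\[
P(A)\le4\pi k-2\pi+\eps .
\]
\end{thm}

\begin{proof}
A finite union of geodesic segments has neighborhoods of arbitrarily small perimeter. So we may assume that $\varphi(L)$ contains a nondegenerate triangle. We may also assume that $W$ is connected.

{\bf Step 1. A surface of bounded genus.}
Let $p:N\to W$ be the cover corresponding to the image of $\pi_1L$ in $\pi_1W$. The map $\varphi$ lifts to $N$. The image of the lift is a connected balanced polyhedron $K$ with $p(K)=\varphi(L)$.

By Remark \ref{rem:aspherical} and (T), there is a compact smooth $3$-dimensional submanifold $Y$ in the interior of $N$ which contains $K$ in its interior and has $\pi_1Y=\pi_1N$. If $g_1,g_2,\dots$ are the genera of the components of $\partial Y$, then Poincar\'e--Lefschetz duality gives
\begin{equation}\label{eq:genus}
\sum_ig_i\le b_1(Y)\le k .
\end{equation}
By Lemma \ref{lem:links}, we may enlarge $K$ inside the interior of $Y$ so that all its links are connected.

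{\bf Step 2. Straightening.}
Let $U$ be the disjoint union of the completions of the components of $N\setminus K$. Let $\iota:U\to N$ be the natural $1$-Lipschitz map. We regard $\partial Y$ as a surface in $U$. By Proposition \ref{prop:cat} and (C3), the universal cover of each component of $U$ is $\CAT(-1)$.

A spherical component of $\partial Y$ lifts to this cover, and we contract it to a point along geodesics. On a component of genus $g\ge1$, choose a triangulation with one vertex and $4g-2$ triangles. Working equivariantly in the universal covers, replace each edge by the geodesic with the same endpoints. Then fill each triangle, using (C4), by a Lipschitz triangle of area $\le\pi$. The new map is joined to the old one by the geodesic homotopy, which is Lipschitz.

We obtain an integral Lipschitz $3$-chain $b$ in $U$ with
\[
\partial b=z-[\partial Y],\qquad \operatorname{area}(z)\le\pi\sum_{g_i\ge1}(4g_i-2)\le4\pi k-2\pi ,
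\]
where the last inequality follows from \eqref{eq:genus}.

{\bf Step 3. Pushing off the faces.}
Cover the closure of the set of points of $K$ whose link is not a great circle by $O(1/\delta)$ open balls of radius $\delta$. For small $\delta$, their union $B$ lies in the interior of $Y$ and has $P(B)<\eps/2$.

Near $\iota^{-1}(K\setminus B)$, the space $U$ is a smooth manifold with totally geodesic boundary. Extend the inward unit normal to a collar of this boundary. Multiply it by a nonnegative cutoff function which is positive on $\iota^{-1}(K\setminus B)$ and has compact support in the smooth part of $U$, away from $\partial Y$ and $\partial N$. Let $\psi_t:U\to U$, $t\ge0$, be the flow of this vector field.

The Lipschitz constant of $\psi_t$ tends to $1$ as $t\to0$. For $t>0$, the image of $\iota\psi_t$ misses $K\setminus B$. So for small $t>0$ the chain
\[
Z=[Y]+(\iota\psi_t)_*b
\]
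has boundary $(\iota\psi_t)_*z$, of area $\le4\pi k-2\pi+\eps/2$.

{\bf Step 4. The enclosed region.}
Extend $p$ over an open collar of $W$ in $M$, so that $Z$ lies in a manifold without boundary. By (P4), the multiplicity of $Z$ is an integer-valued function $u$, with compact support in $N$ and with total variation $\le4\pi k-2\pi+\eps/2$. The compact support of $(\iota\psi_t)_*b$ misses $K\setminus B$, so $u=1$ on a neighborhood of $K\setminus B$.

Therefore $\wh A=\{u\ge1\}\cup B$ surrounds $K$. By (P2), its perimeter is at most $4\pi k-2\pi+\eps$. The set $A=p(\wh A)\subset W$ surrounds $\varphi(L)$, and $P(A)\le P(\wh A)$ by (P3).
\end{proof}

\section{The isoperimetric bound}

\subsection{Statement of the theorem}

\begin{thm}\label{thm:main}
Let $\Lambda\subset\Isom(\HH^3)$ be a lattice. Let $\Gamma\subset\Lambda$ be a subgroup generated by $r$ elements whose limit set is the whole sphere at infinity. Then
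\[
I_\Lambda(v)\le4\pi(r-1)\qquad\text{for all }0<v<V(\Lambda).
\]
\end{thm}

Every subgroup of finite index has full limit set. Taking $\Gamma=\Lambda$ and $v=V(\Lambda)/2$, we obtain:

\begin{cor}\label{cor:cheeger}
Every lattice $\Lambda\subset\Isom(\HH^3)$ satisfies $h(\Lambda)V(\Lambda)\le8\pi(\rk\Lambda-1)$. \qed
\end{cor}

The proof of the theorem requires a slowly growing sequence of balanced complexes, which we construct first.

\subsection{Growing a complex from the generators}\label{subsec:grow}

\paragraph{The base point.}
Let $a_1,\dots,a_r$ generate $\Gamma$. The function $x\mapsto\sum_i d(x,a_ix)^2$ on $\HH^3$ is smooth and convex. It is also proper. Indeed, an unbounded sublevel set would contain a ray, and the endpoint of that ray would be fixed by the non-elementary discrete group $\Gamma$. Let $o$ be a minimum. The vanishing of the gradient at $o$ reads
\begin{equation}\label{eq:balance}
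\sum_{i=1}^r\bigl(\exp_o^{-1}(a_io)+\exp_o^{-1}(a_i^{-1}o)\bigr)=0 .
\end{equation}
Not all terms are zero, since $\Gamma$ does not fix $o$. So the directions of the nonzero terms do not lie in an open hemisphere.

\paragraph{The complexes.}
Let $F$ be the free group on $a_1,\dots,a_r$, acting on $\HH^3$ through $\Gamma$. Let $\mathcal S$ be the simplicial complex whose simplices are all subsets of $F$ with at most four elements. Since $F$ is torsion-free, it acts freely on the simplices of $\mathcal S$. Send $w\in F$ to $wo$, extend affinely in Minkowski space, and project radially. This defines an equivariant map
\[
\wt\varphi:\mathcal S\longrightarrow\HH^3,
\]
straight on each simplex. Let $\mathcal T\subset\mathcal S$ be the Cayley tree of $F$.

\begin{lem}\label{lem:grow}
Let $Q_1,\dots,Q_l$ be $3$-simplices of $\mathcal S$, and let $\eps>0$. There are $F$-invariant subspaces
\[
\mathcal T=\wt L_0\subset\wt L_1\subset\dots\subset\wt L_q\subset\mathcal S
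\]
with the following properties.
\begin{enumerate}
\item[(a)] $\wt L_{j+1}$ is the union of $\wt L_j$ and the $F$-orbit of one triangle, whose image under $\wt\varphi$ has area $<\eps$.
\item[(b)] $\wt L_q$ contains the boundaries of all the $Q_i$.
\item[(c)] Each $\wt L_j$ is simply connected and is a union of finitely many $F$-orbits of simplices of dimension $\le2$. It satisfies condition (2) of Definition \ref{def:complex} with respect to $\wt\varphi$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a finite subtree of $\mathcal T$ containing the vertices of all the $Q_i$. We order the triangles with vertices in this subtree as follows. First come the triangles $(x,y,z)$ in which $y$ is the neighbor of $z$ on the path from $x$ to $z$ in the tree, listed by increasing distance from $x$ to $z$. The other triangles follow in any order. Each triangle then has two sides which belong to $\mathcal T$ or to earlier triangles.

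Add the $F$-orbits of these triangles in order, skipping those already present. This achieves (b). A triangle with degenerate image is added in one step. A triangle $(x,y,z)$ with nondegenerate image and with old sides $[x,y]$, $[y,z]$ is added in several steps. Namely, choose points $y=z_0,z_1,\dots,z_s=z$ along $[y,z]$ so that the image of each $(x,z_i,z_{i+1})$ has area $<\eps$, and add the orbits of these triangles in turn. This achieves (a).

At each step, any new edge is homotopic, through the new triangle, to a path in the previous space. So all the $\wt L_j$ are simply connected. Each of them is a union of simplices of $\mathcal S$ and of at most one orbit of triangles $(x,y,z_i)$ with $0<i<s$. Condition (2) holds at the vertices of $\mathcal S$ by \eqref{eq:balance}. It holds at $z_i$ because this point is interior to an edge with nonconstant image.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

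Suppose that $I_\Lambda(v)>4\pi(r-1)$ for some $v$. Choose $c$ and $\eps>0$ with
\[
4\pi(r-1)+4\eps<c<I_\Lambda(v).
\]
The group $\Lambda$ is residually finite and $\Gamma$ is infinite. So we can choose $\Lambda'$ in \S\ref{subsec:profile} such that the image of $\Gamma$ in $G$ has order $m>(2\pi+1)/\eps$. The kernel $F'$ of $F\to G$ is free of rank $m(r-1)+1$.

Since $\Gamma$ has full limit set, the convex hull of the orbit $\Gamma o$ is all of $\HH^3$. By Carath\'eodory's theorem, the images of the countably many $3$-simplices of $\mathcal S$ cover $\HH^3$. As $nv<\vol(M)$, we can choose $3$-simplices $Q_1,\dots,Q_l$ with nondegenerate images whose projections to $M$ cover volume greater than $nv$.

Apply Lemma \ref{lem:grow} and put $L_j=\wt L_j/F'$. The map $\wt\varphi$ induces a map $\varphi:L_j\to M$, which is a balanced complex with $\pi_1L_j=F'$. Put
\[
K_j=\bigcup_{g\in G}g\,\varphi(L_j).
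\]
The set $\varphi(L_j)$ is preserved by the image of $\Gamma$ in $G$, so $n/m$ of its translates suffice to cover $K_j$.

\paragraph{Every $K_j$ is small.}
This is clear for $K_0$, a finite union of geodesic segments. Suppose that $K_j$ is small and $j<q$. By Proposition \ref{prop:hull}, it lies in the interior of an invariant mean convex domain $W$ with $\vol(W)<nv$. By Theorem \ref{thm:wrap}, applied with error $1$, the set $\varphi(L_j)$ is surrounded by a subset of $W$ of perimeter at most
\[
4\pi\bigl(m(r-1)+1\bigr)-2\pi+1<m\bigl(4\pi(r-1)+\eps\bigr).
\]
The union of $n/m$ translates of this subset lies in $W$ and surrounds $K_j$. Both $W$ and $K_j$ are invariant. So Lemma \ref{lem:average}, applied to this union, gives an invariant set $A\subset W$ surrounding $K_j$ with
\[
P(A)<n\bigl(4\pi(r-1)+\eps\bigr).
\]

The set $K_{j+1}$ is the union of $K_j$ and the $n$ translates of an immersed geodesic triangle of area $<\eps$. As $\delta\to0$, the $\delta$-neighborhood of a triangle in $\HH^3$ has volume tending to $0$ and perimeter tending to twice the area of the triangle. Add to $A$ the $n$ translates of the projection of such a neighborhood. For small $\delta$, the result is an invariant set surrounding $K_{j+1}$, of volume $<nv$. By (P2) and (P3), its perimeter is less than
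\[
P(A)+3n\eps<nc .
\]
Hence $K_{j+1}$ is small.

\paragraph{The contradiction.}
By Proposition \ref{prop:hull}, the set $K_q$ lies in a mean convex domain $W$ with $\vol(W)<nv$. The components of $W$ are aspherical (Remark \ref{rem:aspherical}). So each map $\partial Q_i\to W$ extends to a map $Q_i\to W$. Lift this extension to $\HH^3$ so that it agrees with $\wt\varphi$ on $\partial Q_i$. It has degree $\pm1$ over every interior point of the tetrahedron $\wt\varphi(Q_i)$, so its image contains that tetrahedron. Thus $W$ contains the projections of all the $\wt\varphi(Q_i)$, and $\vol(W)>nv$. This contradiction proves the theorem. \qed

\section{Applications}

\subsection{The spectral gap}

Let $\lambda_1(\Lambda)$ be the bottom of the spectrum of the Laplacian on the orthogonal complement of the constants in $L^2(\HH^3/\Lambda)$.

\begin{cor}\label{cor:spectral}
In the situation of Theorem \ref{thm:main}, we have
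\[
\bigl(1-e^{-\lambda_1(\Lambda)}\bigr)\,V(\Lambda)\le16\pi(r-1).
\]
\end{cor}

\begin{proof}
We use the heat kernel form of Buser's inequality, following Ledoux \cite{ledoux}. Write $X=\HH^3/\Lambda$ and $V=V(\Lambda)$. Let $H$ be the heat operator at time $1$, and $\kappa(x,y)$ its kernel on $\HH^3$. Let $u$ be the indicator function of a set $E\subset X$ of volume $V/2$ and finite perimeter. The spectral theorem gives
\[
D:=\int_X\int_{\HH^3}|u(x)-u(y)|\,\kappa(x,y)\,dy\,dx=2\langle u,(1-H)u\rangle\ge\bigl(1-e^{-\lambda_1(\Lambda)}\bigr)V/2 .
\]

Fix $s>0$. For a smooth function $w$, average $|w(\exp_x(s\xi))-w(x)|$ over unit vectors $\xi$ and integrate over $x\in X$. The result is at most $\frac s2\int_X|\nabla w|$. This follows from the invariance of the Liouville measure under the geodesic flow, since the mean of $|\cos\theta|$ over $S^2$ is $\frac12$. By approximation, the same estimate holds for $u$, with $P(E)$ in place of $\int_X|\nabla w|$. Hence $D\le\bar s\,P(E)/2$, where $\bar s=\int d(x,y)\kappa(x,y)\,dy$.

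The function $y\mapsto\cosh d(x,y)$ is an eigenfunction of $\dv\nabla$ with eigenvalue $3$. So Jensen's inequality gives $\cosh\bar s\le e^3$, whence $\bar s<4$ and $D\le2P(E)$. It remains to take the infimum over $E$ and apply Theorem \ref{thm:main}.
\end{proof}

\subsection{Arithmetic lattices}

An arithmetic lattice in $\mathrm{PSL}_2(\mathbb C)$ is called {\em congruence} if it contains a principal congruence subgroup. We use three known facts, see \cite{borel, burger-sarnak} and the account in \cite{agol:reflection}.
\begin{enumerate}
\item[(1)] A congruence lattice has $\lambda_1\ge3/4$. This rests on the work of Gelbart--Jacquet and Jacquet--Langlands.
\item[(2)] Every arithmetic lattice lies in a maximal one, and maximal arithmetic lattices are congruence.
\item[(3)] There are finitely many conjugacy classes of arithmetic lattices of bounded covolume.
\end{enumerate}

\begin{cor}\label{cor:arith}
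(a) There is an absolute constant $C$ such that every congruence arithmetic lattice $\Lambda\subset\mathrm{PSL}_2(\mathbb C)$ satisfies
\[
1+V(\Lambda)/100\le\rk\Lambda\le C\,V(\Lambda).
\]

(b) For each $r$, the arithmetic lattices in $\mathrm{PSL}_2(\mathbb C)$ generated by $r$ elements lie in finitely many commensurability classes, up to conjugation.
\end{cor}

\begin{proof}
We have $16\pi/(1-e^{-3/4})<100$. So the lower bound in (a) follows from Corollary \ref{cor:spectral} and (1). The upper bound is the theorem of Gelander \cite{gelander}.

For (b), let $\Gamma$ be an arithmetic lattice with $r$ generators, and let $\Lambda\supset\Gamma$ be maximal. By (1), (2) and Corollary \ref{cor:spectral}, we have $V(\Lambda)\le100(r-1)$. Now apply (3).
\end{proof}

\subsection{Rank gradient}

Let $\Gamma\supset\Gamma_1\supset\Gamma_2\supset\cdots$ be a chain of subgroups of finite index. By Schreier's inequality, the numbers $(\rk\Gamma_i-1)/[\Gamma:\Gamma_i]$ do not increase. Their limit is the {\em rank gradient} of the chain \cite{lackenby:rank}.

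\begin{cor}\label{cor:gradient}
Let $\Gamma$ be the fundamental group of a closed orientable hyperbolic $3$-manifold.

(a) If $h(\Gamma_i)\ge h_0>0$ for all $i$, then the rank gradient of the chain is at least $h_0V(\Gamma)/(8\pi)$.

(b) There are two chains of normal subgroups of finite index in $\Gamma$, both with trivial intersection, such that one has positive rank gradient and the other has rank gradient $0$.
\end{cor}

\begin{proof}
Part (a) is Corollary \ref{cor:cheeger} applied to each $\Gamma_i$.

Long, Lubotzky and Reid \cite{LLR} construct a normal chain with trivial intersection and with property $(\tau)$, that is, with $\inf_ih(\Gamma_i)>0$. By (a), its rank gradient is positive.

By Agol's theorem \cite{agol:haken}, some finite cover of the manifold fibers over the circle. Its cyclic covers give subgroups of $\Gamma$ of bounded rank and unbounded index. Let $\Gamma_i$ be the intersection of all subgroups of index $\le i$. This is a normal chain with trivial intersection, and it eventually enters each of the subgroups just described. By Schreier's inequality, its rank gradient is $0$.
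\end{proof}

\begin{rem}
The Heegaard genus of a closed orientable hyperbolic $3$-manifold is at most a constant times its volume, by the thick--thin decomposition. So Corollary \ref{cor:cheeger} bounds the ratio of genus to rank by a constant times $1/h$. The ratio therefore stays bounded along the expanding towers considered in \cite{AN}. We do not prove that it is bounded for all hyperbolic $3$-manifolds: the projection in Theorem \ref{thm:wrap} retains the bound on the area of the surface, but loses the bound on its genus.
\end{rem}

\appendix

\section{Geometric preliminaries}\label{app}

\subsection{Sets of finite perimeter}

The perimeter of a measurable subset of a Riemannian $3$-manifold is the total variation of its indicator function. For a smooth domain it is the area of the boundary. We use the following facts, see \cite{federer, maggi, morgan}.
\begin{enumerate}
\item[(P1)] In a manifold of finite volume, a sequence of sets of bounded perimeter has a subsequence converging in $L^1$. The perimeter is lower semicontinuous under this convergence.
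\item[(P2)] The total variation of an integer-valued function $u$ equals $\sum_{k\in\mathbb Z}P(\{u\ge k\})$. In particular, $P(E\cup E')+P(E\cap E')\le P(E)+P(E')$.
\item[(P3)] If $p$ is a Riemannian covering and $E$ is relatively compact, then $P(p(E))\le P(E)$. Indeed, summation over the fibers does not increase total variation, and (P2) applies to the sum of $1_E$ over the fibers.
\item[(P4)] An integral Lipschitz $3$-chain in an oriented Riemannian $3$-manifold is given, as a current, by an integer-valued function supported in its image. The total variation of this function is at most the area of the boundary of the chain.
\item[(P5)] Let $f$ be smooth. Suppose that $W$ minimizes $P(E)-\int_Ef$ with respect to all modifications in sufficiently small balls. Then, up to a null set, $W$ is a closed domain with smooth embedded boundary of mean curvature $f$.
\end{enumerate}

\subsection{Upper curvature bounds}

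We follow the terminology of \cite{BH}.
\begin{enumerate}
\item[(C1)] A Riemannian manifold with boundary is locally $\CAT(-1)$ in its path metric if its sectional curvatures are $\le-1$, and the intrinsic sectional curvature of the boundary is $\le-1$ on every tangent plane all of whose normal curvature vectors point outward \cite{ABB}. For a hyperbolic $3$-manifold with mean convex boundary there are no strictly concave boundary points, so the criterion applies.
\item[(C2)] The hyperbolic cone over a $\CAT(1)$ space is $\CAT(-1)$. A finite piecewise spherical $2$-complex is locally $\CAT(1)$ if its links contain no embedded loop of length $<2\pi$. A compact, locally $\CAT(1)$ length space is $\CAT(1)$ unless it contains an isometrically embedded circle of length $<2\pi$. See \cite[II.3.14, II.5.6, II.4.16]{BH}.
\item[(C3)] The universal cover of a complete, connected, locally $\CAT(-1)$ length space is $\CAT(-1)$, and hence contractible \cite[II.4.1]{BH}.
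\item[(C4)] For a geodesic triangle in a $\CAT(-1)$ space, the natural map from the boundary of its comparison triangle in $\HH^2$ extends to a $1$-Lipschitz map of the solid comparison triangle. This is a case of Reshetnyak's majorization theorem \cite{reshetnyak}. The extension has area $\le\pi$.
\end{enumerate}

\subsection{Tameness of covers}

The following statement, known as Simon's conjecture, is a consequence of geometrization and of the tameness theorem of Agol and Calegari--Gabai \cite{agol:tame, CG}. The deduction is due to Long and Reid, see \cite[\S9]{canary}. We recall that a compact orientable aspherical $3$-manifold is irreducible.
\begin{enumerate}
\item[(T)] Let $N$ be a connected cover of the interior of a compact orientable irreducible $3$-manifold. If $\pi_1N$ is finitely generated, then $N$ is homeomorphic to the interior of a compact $3$-manifold. In particular, every compact subset of $N$ lies in the interior of a compact smooth submanifold whose inclusion in $N$ is a homotopy equivalence.
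\end{enumerate}

\begin{thebibliography}{99}

\bibitem{AN} M. Ab\'ert, N. Nikolov. Rank gradient, cost of groups and the rank versus Heegaard genus problem. {\em J. Eur. Math. Soc.} {\bf 14} (2012).

\bibitem{agol:tame} I. Agol. Tameness of hyperbolic $3$-manifolds. arXiv:math/0405568.

\bibitem{agol:reflection} I. Agol. Finiteness of arithmetic Kleinian reflection groups. In: Proceedings of the ICM (Madrid, 2006), vol. II.

\bibitem{agol:haken} I. Agol. The virtual Haken conjecture (with an appendix by I. Agol, D. Groves, J. Manning). {\em Doc. Math.} {\bf 18} (2013).

\bibitem{ABB} S. Alexander, I. D. Berg, R. Bishop. Geometric curvature bounds in Riemannian manifolds with boundary. {\em Trans. Amer. Math. Soc.} {\bf 339} (1993).

\bibitem{AKP} S. Alexander, V. Kapovitch, A. Petrunin. An Invitation to Alexandrov Geometry: CAT(0) Spaces. Springer, 2019.

\bibitem{BS} I. Biringer, J. Souto. A finiteness theorem for hyperbolic $3$-manifolds. {\em J. London Math. Soc.} {\bf 84} (2011).

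\bibitem{BS:thick} I. Biringer, J. Souto. Thick hyperbolic $3$-manifolds with bounded rank. arXiv:1708.01774.

\bibitem{borel} A. Borel. Commensurability classes and volumes of hyperbolic $3$-manifolds. {\em Ann. Scuola Norm. Sup. Pisa} {\bf 8} (1981).

\bibitem{BH} M. Bridson, A. Haefliger. Metric Spaces of Non-Positive Curvature. Springer, 1999.

\bibitem{burger-sarnak} M. Burger, P. Sarnak. Ramanujan duals II. {\em Invent. Math.} {\bf 106} (1991).

\bibitem{CG} D. Calegari, D. Gabai. Shrinkwrapping and the taming of hyperbolic $3$-manifolds. {\em J. Amer. Math. Soc.} {\bf 19} (2006).

\bibitem{canary} R. Canary. Marden's tameness conjecture: history and applications. In: Geometry, Analysis and Topology of Discrete Groups, International Press, 2008.

\bibitem{federer} H. Federer. Geometric Measure Theory. Springer, 1969.

\bibitem{FMW} M. Fraczyk, S. Mellick, A. Wilkens. Poisson--Voronoi tessellations and fixed price in higher rank. arXiv:2307.01194.

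\bibitem{gelander} T. Gelander. Volume versus rank of lattices. {\em J. Reine Angew. Math.} {\bf 661} (2011).

\bibitem{lackenby:rank} M. Lackenby. Expanders, rank and graphs of groups. {\em Israel J. Math.} {\bf 146} (2005).

\bibitem{lackenby:heegaard} M. Lackenby. Heegaard splittings, the virtually Haken conjecture and property $(\tau)$. {\em Invent. Math.} {\bf 164} (2006).

\bibitem{ledoux} M. Ledoux. A simple analytic proof of an inequality by P. Buser. {\em Proc. Amer. Math. Soc.} {\bf 121} (1994).

\bibitem{li} T. Li. Rank and genus of $3$-manifolds. {\em J. Amer. Math. Soc.} {\bf 26} (2013).

\bibitem{LLR} D. Long, A. Lubotzky, A. Reid. Heegaard genus and property $\tau$ for hyperbolic $3$-manifolds. {\em J. Topol.} {\bf 1} (2008).

\bibitem{maggi} F. Maggi. Sets of Finite Perimeter and Geometric Variational Problems. Cambridge Univ. Press, 2012.

\bibitem{morgan} F. Morgan. Regularity of isoperimetric hypersurfaces in Riemannian manifolds. {\em Trans. Amer. Math. Soc.} {\bf 355} (2003).

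\bibitem{reshetnyak} Yu. G. Reshetnyak. Inextensible mappings in a space of curvature no greater than $K$. {\em Siberian Math. J.} {\bf 9} (1968).

\bibitem{soma} T. Soma. Existence of ruled wrappings in hyperbolic $3$-manifolds. {\em Geom. Topol.} {\bf 10} (2006).

\end{thebibliography}
\end{document}
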